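\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}
\title[Closed geodesics and spectral exponential sums]{A power saving in the prime geodesic theorem for compact ball quotients and their quaternionic and octonionic analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We improve by a power the classical error term in the prime geodesic theorem for every compact complex, quaternionic or octonionic hyperbolic manifold which is not real hyperbolic. For a ball quotient of complex dimension $n\geq2$, arithmetic or not, the error term $x^{2n-1/2}$ becomes $x^{2n-1/2-\delta}$. The main input is cancellation in the spectral sum $\sum_{t_j\asymp T}x^{it_j}$ at the critical size of $T$. We obtain it by cutting each closed geodesic into a short and a long arc and proving a truncated fourth moment bound for the sum over the short arcs.
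\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be the hyperbolic space of dimension $n\geq2$ over $\F=\mathbb{C}$, $\mathbb{H}$ or $\mathbb{O}$ (with $n=2$ in the last case), with sectional curvatures in $[-4,-1]$. Let $\Gamma$ be a torsion-free cocompact lattice in the identity component $G$ of its isometry group. We put
$$m=\dim_\R X,\qquad 2\rho=m+\dim_\R\F-2\geq4,$$
so that large balls of radius $r$ have volume $\asymp e^{2\rho r}$. We study the number of closed geodesics on $\Gamma\backslash X$. All implied constants may depend on $\Gamma$.

\subsection{The prime geodesic theorem}
For $1\neq g\in\Gamma$ let $\ell(g)$ be the translation length and $\ell_0(g)$ the length of the underlying primitive geodesic. Summing over non-trivial conjugacy classes, put
$$\Psi(x)=\sum_{\{g\}:\ e^{\ell(g)}\leq x}\ell_0(g).$$
Write the Laplace eigenvalues of $\Gamma\backslash X$ as $\rho^2+t_j^2$, with $t_j\geq0$ when $t_j$ is real. Those below $\rho^2$ have the form $s_j(2\rho-s_j)$ with $\rho<s_j\leq2\rho$. The classical form of the prime geodesic theorem is
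\begin{equation}\label{classical}
\Psi(x)=\sum_{s_j>\rho}\frac{x^{s_j}}{s_j}+E(x),\qquad E(x)\ll x^{2\rho-\rho/m}.
\end{equation}
This exponent goes back to DeGeorge \cite{DG}; see also Gangolli \cite{Ga} and Gangolli--Warner \cite{GW}. It corresponds to the exponent $3/4$ for hyperbolic surfaces \cite{Ra} and to $5/3$ for hyperbolic $3$-manifolds \cite{Sa}.

\subsection{Spectral exponential sums}
The size of $E(x)$ is governed by the sums
$$S(T,x)=\sum_{t_j>0}W(t_j/T)\,x^{it_j},\qquad W\in C_c^\infty([1/2,2]).$$
Weyl's law gives $S(T,x)\ll T^m$, and this trivial bound at $T=x^{\rho/m}$ produces (\ref{classical}).

For the modular surface, Iwaniec \cite{Iw} found cancellation in these sums and went below $3/4$. His result was sharpened by Luo--Sarnak \cite{LS}, Soundararajan--Young \cite{SY} and recently Acosta Reche \cite{AR}; for the Picard group see \cite{BCCFL}. These works rely on the Kuznetsov formula and on $L$-functions. To our knowledge, the literature contains no improvement of the exponent in (\ref{classical}) for any of the manifolds considered here.

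\subsection{Statement of results}
Our main estimate is the following.

\begin{thm}\label{spectral}
There is $\delta=\delta(\Gamma)>0$ such that
$$S(T,x)\ll T^{m-\delta}\qquad\text{whenever}\quad T^{m-\delta}\leq x^\rho\leq T^{m+\delta}.$$
The bound is uniform for $W$ in bounded subsets of $C_c^\infty([1/2,2])$.
\end{thm}

From it we deduce the improved prime geodesic theorem.

\begin{thm}\label{main}
There is $\delta'=\delta'(\Gamma)>0$ such that $E(x)\ll x^{2\rho-\rho/m-\delta'}$.
\end{thm}

For $\F=\mathbb{C}$ we have $m=2\rho=2n$, and the theorem passes the square-root barrier for short intervals.

\begin{cor}
Let $\Gamma\backslash X$ be a compact ball quotient of complex dimension $n\geq2$. Then $E(x)\ll x^{2n-1/2-\delta'}$, and
$$\Psi(x+y)-\Psi(x)\sim x^{2n-1}y\qquad\text{for}\quad x^{1/2-\delta'/2}\leq y=o(x).$$
\end{cor}

\begin{remark}
No arithmetic assumption is made, and the result includes all compact complex hyperbolic surfaces, such as the fake projective planes. We do not obtain a numerical value of $\delta$. It depends on the spectral gap of $\Gamma$ and on certain \L ojasiewicz exponents.
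\end{remark}

\begin{remark}
We write a closed geodesic as $v\gamma$, where $v$ runs over slightly more than $T$ short elements of $\Gamma$. The sum over $v$ is a superposition of waves of frequency $T$ on a space of dimension $2m-1$, evaluated at a point determined by $\gamma$. We show that these waves behave as if they were $4$-wise independent.

Splitting long orbits into pieces to exhibit cancellation is familiar from Dolgopyat \cite{Do} and Bourgain--Dyatlov \cite{BD}. Our treatment of points lying on many wave fronts combines a Calder\'on--Zygmund stopping time with the high--low method of Guth, Solomon and Wang \cite{GSW}.
\end{remark}

\section{From spectral exponential sums to closed geodesics}

\subsection{The trace formula}
For even $F\in C_c^\infty(\R)$ put $\hat F(t)=\int F(u)e^{itu}du$. The Selberg trace formula \cite{Ga} reads
\begin{equation}\label{trace}
\sum_j\hat F(t_j)=\int_\R\hat F(t)\mu(t)\,dt+\sum_{\{g\}}\frac{\ell_0(g)\,e^{-\rho\ell(g)}}{\Delta(g)}F(\ell(g)).
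\end{equation}
Here $0<\Delta(g)=1+O(e^{-\ell(g)})$. The function $\mu$ is a multiple of the Plancherel density and satisfies $\mu^{(i)}(t)\ll_i(1+|t|)^{m-1-i}$. We also use the bound $\#\{j:|t_j-t|\leq1\}\ll t^{m-1}$ for $t\geq1$, see \cite{Ho}.

Fix $o\in X$ and $0\leq\chi\in C_c^\infty(X)$ with $\sum_{\gamma\in\Gamma}\chi(\gamma z)=1$. Let $c_g$ be the axis of $g$, with unit speed and oriented towards the attracting fixed point. Centralizers in $\Gamma$ are cyclic, so unfolding gives
\begin{equation}\label{unfold}
\sum_{\{g\}}\ell_0(g)F(\ell(g))=\sum_{1\neq g\in\Gamma}F(\ell(g))\int_\R\chi(c_g(u))\,du.
\end{equation}
Only elements with $d(o,go)\leq\ell(g)+O(1)$ contribute on the right. In particular $\Psi(x)\ll x^{2\rho}$.

\subsection{Proof of Theorem \ref{main} assuming Theorem \ref{spectral}}
Put $R=\log x$ and $\kappa=\rho/m<1$, and let $2\leq Y\leq\min(x,x^{2\kappa})$. Fix an even $\phi\geq0$ in $C_c^\infty((-1,1))$ with integral $1$. We apply (\ref{trace}) to the convolution $F$ of $2\cosh(\rho u)1_{[-R,R]}(u)$ with $Y\phi(Yu)$. Then
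$$\hat F(t)=\hat\phi(t/Y)\sum_\pm\frac{2\sinh((\rho\pm it)R)}{\rho\pm it}.$$
Up to $O(x^{2\rho}/Y)$, the sum over $\{g\}$ lies between $\Psi(xe^{-1/Y})$ and $\Psi(xe^{1/Y})$. The integral against $\mu$ is $O(x^\rho)$ by repeated integration by parts. Replacing $x$ by $xe^{\pm1/Y}$, we get
$$E(x)\ll\frac{x^{2\rho}}{Y}+x^\rho+x^\rho\max_{x'=xe^{\pm1/Y}}\Big|\sum_{t_j\geq1}\frac{\hat\phi(t_j/Y)}{\rho+it_j}(x')^{it_j}\Big|.$$
Split the last sum smoothly into dyadic pieces $t_j\asymp T$. Trivially, each piece is $\ll_A T^{m-1}(1+T/Y)^{-A}$, and $Y=x^\kappa$ gives (\ref{classical}).

Now take $Y=x^{\kappa+\delta'}$ with $\delta'$ small. The trivial bound is sufficient when $T\leq x^{\kappa-\delta'}$ or $T\geq x^{\kappa+2\delta'}$. In the remaining range Theorem \ref{spectral} applies, and the contribution to $E(x)$ is
$$\ll x^{\rho+(\kappa+2\delta')(m-1-\delta)}\ll x^{2\rho-\kappa-\delta'}$$
if $\delta'$ is small enough in terms of $\delta$. \qed

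\section{Cancellation in spectral exponential sums}
In this section we reduce Theorem \ref{spectral} to Proposition \ref{mainprop} below. We assume that $\delta$ is small and $T$ is large, and we put
$$d=m-1,\quad D=2d+1,\quad K=T^{12\delta},\quad \tau=K/T,\quad N=TK.$$
We write $R=\log x=R_1+R_2$ with $e^{2\rho R_1}=N$. Since $2\rho\leq3m/2-2$, we have $e^{R_2}\geq T^{4/3}$. A quantity is called \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. Since $x^{-\rho/m}\leq\tau$, the classical bound (\ref{classical}) gives
\begin{equation}\label{short}
\sum_{\{g\}:\ \ell(g)-R\ll\tau}\ell_0(g)\ll\tau x^{2\rho}.
\end{equation}

\subsection{The geometry of $X$}
We identify $\partial X$ with the unit sphere $S^d$ in the tangent space at $o$, and let $c_\xi$ be the ray from $o$ to $\xi$. As $u\to\infty$, put
$$b(z,\xi)=\lim\big(d(z,c_\xi(u))-u\big),\qquad\Phi(\xi,\eta)=\lim\big(d(c_\xi(u),c_\eta(u))-2u\big).$$
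In the model by Hermitian matrices \cite[\S19]{Mo}, $X$ is an orbit in a finite-dimensional real representation $V$ of $G$. This representation has an invariant bilinear form with $\langle z,w\rangle=\cosh^2d(z,w)$. An element of translation length $\ell>0$ has the simple eigenvalue $e^{2\ell}$ on $V$, and its other eigenvalues have modulus at most $e^\ell$. The vectors $\hat\xi=\lim4e^{-2u}c_\xi(u)$ depend algebraically on $\xi$ and satisfy
$$\langle z,\hat\xi\rangle=e^{2b(z,\xi)},\qquad\langle\hat\xi,\hat\eta\rangle=4e^{2\Phi(\xi,\eta)}.$$
Let $r(\gamma)=d(o,\gamma o)$, and let $\gamma^\pm\in\partial X$ be the direction of $\gamma^{\pm1}o$. The Cartan decomposition gives the following identity of operators on $V$:
\begin{equation}\label{rankone}
e^{-2r(\gamma)}\gamma=\tfrac14\langle\,\cdot\,,\widehat{\gamma^-}\rangle\,\widehat{\gamma^+}+O(e^{-r(\gamma)}).
\end{equation}

The complement of a point in $\partial X$ is a group $\mathfrak v\oplus\mathfrak z$ of Heisenberg type \cite{CDKR}, with $\dim\mathfrak v\geq2$ and $\dim\mathfrak z\geq1$. The maps defined by $J_UZ\cdot z=U\cdot[Z,z]$ satisfy $|J_UZ|=|U||Z|$. For $\xi=(z,t)$ and $\eta=(Z,U)$ we have
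\begin{equation}\label{gauge}
\Phi(\xi,\eta)=\tfrac12\log\big(|z-Z|^4+|t-U-2[Z,z]|^2\big),
\end{equation}
up to adding a function of $\xi$ alone and a function of $\eta$ alone. The gradient of (\ref{gauge}) at $\xi=0$ is
$$(|Z|^4+|U|^2)^{-1}\big(2(J_U-|Z|^2)Z,\,-U\big),$$
which is the geodesic inversion of $\eta$ up to a linear map. Hence, for each $\xi$,
\begin{equation}\label{twist}
\eta\mapsto\nabla_\xi\Phi(\xi,\eta)\quad\text{is a birational diffeomorphism }\partial X\setminus\{\xi\}\to\R^d.
\end{equation}
If $z$ lies on the geodesic from $\eta$ to $\xi$, then $b(z,\cdot)-\Phi(\cdot,\eta)$ is minimal at $\xi$, so $\nabla_\xi b(z,\xi)=\nabla_\xi\Phi(\xi,\eta)$. Thus $z\mapsto\nabla_\xi b(z,\xi)$ is a submersion of $X$ onto $\R^d$.

\subsection{Reduction to a sum of waves}
Let $\psi$ be the Schwartz function with $\hat\psi=W$. It has Schwartz antiderivatives of all orders. Fix $\theta\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and put $F_0(u)=\theta(u)\psi(Tu)$.

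Apply (\ref{trace}) to $F_0(u-R)+F_0(-u-R)$. The small eigenvalues and the integral against $\mu$ are negligible by integration by parts. Using (\ref{short}), we obtain
\begin{equation}\label{geodesicside}
S(T,x)=Tx^{-\rho}\Sigma+O(T\tau^2x^\rho),\qquad\Sigma=\sum_{\{g\}}\ell_0(g)F_0(\ell(g)-R).
\end{equation}

Let $\cH=\partial X\times\partial X\times\R$, which has dimension $D$. We write its points as $h=(y,s)$ with $y=(\xi,\eta)$. To $\gamma\in\Gamma$ we attach the point
$$h_\gamma=(y_\gamma,\,r(\gamma)-R_2),\qquad y_\gamma=(\gamma^+,\gamma^-).$$
For $v\in\Gamma$ define
$$\varphi_v(y)=\tfrac12\log\big(\tfrac14\langle v\hat\xi,\hat\eta\rangle\big)-R_1,\qquad u_v(h)=s+\varphi_v(y),$$
$$w_v(y)=\int_\R\chi(c(u))\,\chi(v^{-1}c(u+R_1))\,du,$$
where $c$ is the geodesic from $\eta$ to $v\xi$. We put $w_v(y)=0$ if $\eta=v\xi$.

If $w_v(y)\neq0$, then $c$ passes near $o$ and, at time $R_1$ later, near $vo$. So for a large constant $C$ we have
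$$v\in P=\{v\in\Gamma:|r(v)-R_1|\leq C\},$$
and a neighbourhood of $y$ of fixed size is contained in
$$\cY_v=\{y:\Phi(\xi,v^-)\geq-C,\ \Phi(\eta,v^+)\geq-C\}.$$
By (\ref{rankone}) we have on $\cY_v$, together with all derivatives,
\begin{equation}\label{phase}
\varphi_v(y)=r(v)-R_1+\Phi(\xi,v^-)+\Phi(\eta,v^+)+O(e^{-R_1}).
\end{equation}
For the same reason $v\xi$, $v^{-1}\eta$ and $b(vo,\eta)-R_1$ have bounded derivatives on $\cY_v$. Parametrize $c$ by $b(c(u),\eta)=u$. Then $v^{-1}c(u+R_1)$ is the point $z$ of the geodesic from $v^{-1}\eta$ to $\xi$ with $b(z,v^{-1}\eta)=u+R_1-b(vo,\eta)$. Hence every derivative of $w_v$ is bounded uniformly in $v$.

The sum of waves that we shall study is
$$f(h)=\sum_{v\in P}f_v(h),\qquad f_v(h)=w_v(y)\,F_0(u_v(h)).$$
It is supported in a fixed compact subset of $\cH$.

\begin{lemma}\label{cut}
There are $O(\tau x^{2\rho})$ pairs $(v,\gamma)\in P\times\Gamma$ with $y_\gamma\in\cY_v$ and $u_v(h_\gamma)\ll\tau$. Moreover
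$$\Sigma=\sum_{\gamma}f(h_\gamma)+O(T^{-1/3}\tau x^{2\rho}).$$
\end{lemma}
\begin{proof}
Insert $\sum_v\chi(v^{-1}c_g(u+R_1))=1$ into (\ref{unfold}) and write $g=v\gamma$. This gives
$$\Sigma=\sum_{v,\gamma}w_v(\xi_0,\eta_0)F_0(\ell(v\gamma)-R),$$
where $\xi_0$ and $\eta_0$ are the attracting fixed points of $\gamma v$ and $\gamma^{-1}v^{-1}$. By (\ref{rankone}), for $v\in P$,
$$\operatorname{tr}_V(v\gamma)=e^{2r(\gamma)+2R_1}\big(e^{2\varphi_v(y_\gamma)}+O(e^{-r(\gamma)})\big).$$

Suppose either that $(v,\gamma)$ contributes to the sum above, or that $y_\gamma\in\cY_v$ and $|u_v(h_\gamma)|\leq1$. Then $r(\gamma)=R_2+O(1)$ and $\ell(v\gamma)=R+O(1)$. In the first case this holds because the axis passes near $o$, $vo$ and $v\gamma o$ in this order. In the second case it follows from the formula for the trace. That formula now yields
$$\ell(v\gamma)-R=u_v(h_\gamma)+O(e^{-R_2}).$$
Applying (\ref{rankone}) to $\gamma v\hat\xi_0=e^{2\ell(v\gamma)}\hat\xi_0$, and to the corresponding equation for $\eta_0$, we also get $(\xi_0,\eta_0)=y_\gamma+O(e^{-R_2})$.

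For these pairs $r(v)+r(\gamma)\leq\ell(g)+O(1)$. So the axis of $g$ passes within $O(1)$ of $o$, and $vo$ lies within $O(1)$ of the point of $[o,go]$ at distance $R_1$ from $o$. Each class $\{g\}$ therefore arises from $O(\ell_0(g))$ pairs, and the first claim follows from (\ref{short}).

For the second claim, the terms with $|u_v(h_\gamma)|>\tau$ are negligible. Each of the other terms changes by $O(Te^{-R_2})=O(T^{-1/3})$ when we replace it by $f_v(h_\gamma)$.
\end{proof}

On average $\sum_v|f_v|$ is $O(K)$. The next proposition, proved in Section \ref{waves}, shows that $f$ is rarely this large.

\begin{prop}\label{mainprop}
If $\delta$ is small enough, then $f=f_1+f_2$ with
$$\|f_1\|_\infty\ll K^{3/4},\qquad\|f_2\|_2\ll K^{1/4},\qquad|f_2|\leq\sum_{v\in P}|f_v|.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{spectral} assuming Proposition \ref{mainprop}]
We shall bound the contribution of $f_2$ by the spectral theorem. To this end we first write $f$ as a superposition of the waves $e^{it\Theta_{z,w}}$, where
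$$\Theta_{z,w}(h)=s+b(z,\xi)+b(w,\eta),\qquad z,w\in X.$$
Choose $0\leq q\in C_c^\infty(X\times X\times(\R\setminus\{0\}))$ which is positive whenever $z,w$ lie in a large ball and $1/4\leq|t|\leq4$. Let $\mathbf A$ be the operator on $\cH$ with kernel
$$A(h,h')=T^D\iiint q(z,w,t)\,e^{iTt(\Theta_{z,w}(h)-\Theta_{z,w}(h'))}\,dz\,dw\,dt.$$
The gradient of $t(\Theta_{z,w}(h)-\Theta_{z,w}(h'))$ in $(z,w,t)$ has size $\asymp|h-h'|$, and its higher derivatives are $O(|h-h'|)$. Hence
\begin{equation}\label{kernel}
A(h,h')\ll_L T^D(1+T|h-h'|)^{-L}\qquad\text{for every }L.
\end{equation}

The map $(z,w,t)\mapsto t\,d_h\Theta_{z,w}$ is a submersion. By the usual change of the phase variables, $\mathbf A$ is therefore a semiclassical pseudodifferential operator with parameter $1/T$. Its principal symbol is a positive multiple of the push-forward of $q$ under this map.

The function $f$ is microlocalized on the covectors $t\,du_v$ with $1/2\leq|t|\leq2$. If the ball is large enough, $\mathbf A$ is elliptic on a neighbourhood of these. The elliptic parametrix construction \cite[Chapters 4 and 14]{Zw} gives an operator $\mathbf B$, with a compactly supported kernel satisfying (\ref{kernel}), such that $f-\mathbf{AB}f$ is negligible.

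From now on $\gamma$ runs over the $O(e^{2\rho R_2})$ elements with $|r(\gamma)-R_2|\leq C_2$, where $C_2$ is a large constant. With $f_3=\mathbf Bf_2$, which satisfies $\|f_3\|_2\ll K^{1/4}$, we get
\begin{equation}\label{split}
\sum_\gamma f(h_\gamma)=\sum_\gamma\int A(h_\gamma,h')f_3(h')\,dh'+O(e^{2\rho R_2}K^{3/4}).
\end{equation}
By (\ref{rankone}) we have $d(z,\gamma w)-R_2=\Theta_{z,w}(h_\gamma)+O(e^{-R_2})$, together with all derivatives in $z$ and $w$. Replacing $\Theta_{z,w}(h_\gamma)$ by $d(z,\gamma w)-R_2$ thus changes $A(h_\gamma,h')$ by at most $T^{-1/3}$ times the right side of (\ref{kernel}). Since $|f_2|\leq\sum|f_v|$, the first part of Lemma \ref{cut} shows that the total change is $O(T^{-1/3}\tau x^{2\rho})$.

Next we insert a factor $\theta((d(z,\gamma w)-R_2)/C_1)$ with $C_1$ large. The error is negligible by integration by parts in $t$. If $C_2$ is large compared with $C_1$, the sum may now be extended to all of $\Gamma$. The main term of (\ref{split}) becomes
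$$T^D\iiint q(z,w,t)\,\mathcal K_{Tt}(z,w)\Big(\int f_3(h')e^{-iTt\Theta_{z,w}(h')}dh'\Big)dz\,dw\,dt,$$
where
$$\mathcal K_\lambda(z,w)=\sum_{\gamma\in\Gamma}k_\lambda(d(z,\gamma w)),\qquad k_\lambda(r)=\theta\Big(\frac{r-R_2}{C_1}\Big)e^{i\lambda(r-R_2)}.$$

For $u\geq1$ and $r\geq1$, the spherical function with parameter $u$ is a sum of two terms $e^{(\pm iu-\rho)r}$, each multiplied by a function whose $r$-derivatives of every order are $O(u^{-d/2})$ \cite[Chapter IV]{He}. So for $|\lambda|\asymp T$ the spherical transform of $k_\lambda$ at $u$ is
$$\ll e^{\rho R_2}u^{-d/2}\big(1+\big|u-|\lambda|\big|\big)^{-2}.$$
At the finitely many remaining spectral parameters it is negligible. By Parseval, the square integral of $\mathcal K_\lambda$ over $(\Gamma\backslash X)^2$ is $O(e^{2\rho R_2})$.

By Cauchy--Schwarz the main term of (\ref{split}) is therefore
$$\ll(T^De^{2\rho R_2})^{1/2}\,(\mathbf Af_3,f_3)_{L^2}^{1/2}\ll(T^De^{2\rho R_2})^{1/2}K^{1/4}.$$
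We have $e^{2\rho R_2}=x^{2\rho}/(TK)$ and $T^D\leq x^{2\rho}T^{2\delta-1}$, so $\Sigma\ll x^{2\rho}T^{\delta-1}K^{-1/4}$. Finally (\ref{geodesicside}) gives
$$S(T,x)\ll T^{m+2\delta}K^{-1/4}=T^{m-\delta}.\qedhere$$
\end{proof}

\section{A truncated fourth moment for a sum of waves}\label{waves}

\subsection{Some lemmas on spacing}
Put $a_v=(v^-,v^+)$ and $r_v=r(v)-R_1$.

\begin{lemma}\label{spacing}
There is $0<c_0<1/(4\rho)$, independent of $\delta$, with the following properties.
\begin{enumerate}
\item[(i)] Every ball of radius $\sigma\geq\sigma_0:=T^{-c_0}$ contains $O(N\sigma^D)$ of the points $(a_v,r_v)$, $v\in P$.
\item[(ii)] Every ball of radius $\sigma\geq e^{-R_1}$ contains $O(N\sigma^{2\rho})$ of the points $a_v$, $v\in P$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\sigma\leq1$. For (i) we follow \cite{EM}. Let $B\subset G$ be the set corresponding to the ball. Multiplying $B$ on both sides by a $\sigma$-neighbourhood of the identity moves the coordinates $(a,r)$ by $O(\sigma)$. The resulting set $B'$ thus has volume $O(N\sigma^D)$.

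Let $\omega\geq0$ be a bump function of mass $1$ and width comparable to $\sigma$ at the identity coset of $\Gamma\backslash G$. Exponential mixing \cite[\S2.4]{KM} gives
$$\#(\Gamma\cap B)\ll\int_{B'}(g\omega,\omega)\,dg\ll N\sigma^D\big(1+\sigma^{-O(1)}e^{-cR_1}\big)$$
for some $c>0$. This proves (i).

For (ii) put $u=\frac12\log(1/\sigma)$. Since the curvature is at least $-4$, two rays from $o$ at angle $\sigma$ stay within $O(1)$ of each other until time $u$. Let $p^\pm$ be the points at distance $u$ from $o$ in the two directions given by the centre of the ball. Every $v$ in question satisfies $d(p^+,vp^-)\leq R_1-2u+O(1)$. There are $O(e^{2\rho(R_1-2u)})$ such $v$.
\end{proof}

The conclusion of Proposition \ref{mainprop} is preserved when we add $O(1)$ pieces. We apply a smooth partition of unity in $y$ and split $P$ into $O(1)$ parts, keeping the notation $f$, $f_v$, $P$ for one piece. We may then assume that $y$ lies in a small coordinate cube $\cY$, that every $a_v$ lies in a small coordinate cube $\cA$, and that the \emph{model phases}
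$$\varphi_a^0(y)=\Phi(\xi,a^-)+\Phi(\eta,a^+),\qquad a=(a^-,a^+),$$
are smooth on a neighbourhood of $\cY\times\cA$. We use algebraic coordinates, and from now on $h\in\cY\times\R$.

By Lemma \ref{spacing}(ii), after a further splitting the $a_v$ are $C_3e^{-R_1}$-separated, where $C_3$ is a large constant. Hence for all $\sigma>0$,
\begin{equation}\label{neighbours}
\#\{v'\neq v:|a_v-a_{v'}|\leq\sigma\}\ll N\sigma^4.
\end{equation}
Moreover (\ref{twist}) and (\ref{phase}) give, for $v\neq v'$ and on a neighbourhood of $\cY$,
\begin{equation}\label{gradient}
|\nabla(\varphi_v-\varphi_{v'})|\asymp|a_v-a_{v'}|,\qquad\nabla^2(\varphi_v-\varphi_{v'})\ll|a_v-a_{v'}|.
\end{equation}

Put
$$I(h)=\{v\in P:|u_v(h)|\leq\tau\}.$$
The terms $f_v(h)$ with $v\notin I(h)$ are negligible. Note that $\tau N=K^2$. By (\ref{gradient}), the set of $h$ with $v,v'\in I(h)$ has measure $O(\tau^2/|a_v-a_{v'}|)$. So (\ref{neighbours}) gives
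\begin{equation}\label{close}
\int\#\{v\neq v'\in I(h):|a_v-a_{v'}|\leq\sigma\}\,dh\ll K^4\sigma^3.
\end{equation}
In the same way,
\begin{equation}\label{diagonal}
\int\Big(\sum_v|f_v|^2\Big)^2dh\ll\frac NT+\sum_{v\neq v'}\frac{T^{-2}}{|a_v-a_{v'}|}\ll K^2.
\end{equation}

\subsection{Applying the lemmas}
We fix the parameters
$$\alpha_0=K^{-8},\qquad H=K^{17},\qquad\beta=K^{-150},\qquad\alpha_1=K^{-A_0}.$$
The large constant $A_0$ will be chosen independently of $\delta$. Afterwards we take $\delta$ so small that $\sigma_0\leq\alpha_1^{10}$.

By a \emph{tuple} we mean a sequence of $j\leq4$ distinct elements of $P$. Its transversality at $h$ is
$$J=|du_{v_1}\wedge\dots\wedge du_{v_j}|.$$
Let $J_0(y,a_1,\dots,a_j)$ be the same expression for the model phases, so that $J=J_0+O(\sigma_0)$.

Let $Q$ be a cube of side $\sigma\leq\sigma_0$, and suppose that $J\geq\alpha_1$ at some point of $Q$. Then some $j\times j$ minor of $(du_{v_i})$ has size $\asymp J$ throughout $Q$, and $(u_{v_i})$ is injective on the corresponding $j$-dimensional slices. Hence
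\begin{equation}\label{cube}
\vol\{h\in Q:v_1,\dots,v_j\in I(h)\}\ll\vol(Q)\,(\tau/\sigma)^jJ^{-1}.
\end{equation}

\begin{lemma}\label{expect}
Let $\cW\subset\cY\times\cA^j$, and let $\cW^+$ be its $O(\sigma_0)$-neighbourhood. Then
$$\int\#\{\text{tuples in }I(h):J\geq\alpha_1,\ (y,a_{v_1},\dots,a_{v_j})\in\cW\}\,dh\ll K^{2j}\vol(\cW^+)^{1/2}.$$
In particular, the tuples with $\alpha_1\leq J<\alpha_0$ contribute $O(1)$.
\end{lemma}
\begin{proof}
Divide $\cY\times\R$ and $\cA$ into cubes of side $\sigma_0$. Once the cubes containing $h$ and $a_v$ are given, the condition $v\in I(h)$ confines $r_v$ to an interval of length $O(\sigma_0)$. This leaves $O(N\sigma_0^D)$ choices for $v$. By (\ref{cube}) the integral is $\ll(\tau N)^j\int_{\cW^+}J_0^{-1}$.

By (\ref{twist}) we may use the gradients $p_i\in\R^{2d}$ as coordinates in place of the $a_i$. Then $J_0$ is comparable to the product of the distances from each $p_i$ to the affine span of its predecessors. These spans have codimension at least $2d-2\geq4$, so $J_0^{-2}$ is integrable. The first claim follows by Cauchy--Schwarz. The second follows from the first, since $\vol\{J_0\leq3\alpha_0\}\ll\alpha_0^2$.
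\end{proof}

Next we treat the points which lie on many wave fronts.

\begin{lemma}\label{heavy}
Let $\Omega_1=\{h:\#I(h)>H\}$. Then
$$\int_{\Omega_1}\#\{\text{tuples in }I(h):J\geq\alpha_0\}\,dh\ll1.$$
\end{lemma}
\begin{proof}
Choose a smooth function $\phi_0$ with $1_{[-2,2]}\leq\phi_0\leq1_{[-3,3]}$. For $\sigma=2^{-i}\sigma_0$ put
$$G_\sigma(h)=\sigma^{-1}\sum_v\phi_0(u_v(h)/\sigma),\qquad n_\sigma(h)=\#\{v:|u_v(h)|\leq\sigma\}.$$
By Lemma \ref{spacing}(i) we have $G_{\sigma_0}\ll N$.

We expand the square of $G_\sigma-G_{2\sigma}$ and integrate against a smooth majorant of $1_\cY$. After the integration over $s$, the term $(v,v')$ becomes $\sigma^{-1}\phi_1((\varphi_v-\varphi_{v'})/\sigma)$, where $\phi_1\in C_c^\infty(\R)$ has integral zero. By (\ref{gradient}) and one integration by parts, its integral over $y$ is
$$\ll\min\big(\sigma^{-1},\,\sigma|a_v-a_{v'}|^{-2}\big).$$
So (\ref{neighbours}) gives $\|G_\sigma-G_{2\sigma}\|_2^2\ll N/\sigma+N^2\sigma$. We sum over the scales between $\sigma$ and $\sigma_0$ and apply Chebyshev's inequality. For a large constant $C_4$ this gives
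\begin{equation}\label{cheb}
\vol\{G_\sigma>C_4N\}\ll(\sigma N)^{-1}+\sigma_0.
\end{equation}

For $h\in\Omega_1$ let $\sigma(h)$ be the largest $\sigma=2^{-i}\sigma_0$ with $n_\sigma(h)>C_4\sigma N$. It exists and satisfies $\sigma(h)\gg H/N$, because $H/N$ is much larger than $\tau$.

Fix $\sigma$, and consider those cubes $Q$ of a grid of side $c\sigma$ which contain a point with $\sigma(h)=\sigma$. Here $c$ is a small constant. On these cubes $G_\sigma>C_4N$, so by (\ref{cheb}) their total volume is $O(1/H)$. On the other hand, only $O(\sigma N)$ elements $v$ belong to $I(h')$ for some $h'\in Q$. This follows from the maximality of $\sigma(h)$, or from Lemma \ref{spacing}(i) if $\sigma=\sigma_0$.

By (\ref{cube}), the $j$-tuples thus contribute $O(\vol(Q)K^{2j}/\alpha_0)$ on each $Q$. Summing over $Q$ and $\sigma$, we get $O(K^8\alpha_0^{-1}H^{-1}\log T)=O(1)$.
\end{proof}

\subsection{A lower bound for the rank of the Hessian}
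It remains to deal with tuples which are not transversal. For these we need the curvature of the wave fronts.

\begin{lemma}\label{rank}
For $1\leq j\leq3$ there is a closed semialgebraic set $Z_j\subset\cY\times\cA^j$ of measure zero such that the following holds for $(y,a_1,\dots,a_j)\notin Z_j$. The gradients $\nabla\varphi^0_{a_i}(y)$ are affinely independent. If $a\notin\{a_1,\dots,a_j\}$ and
$$\nabla\varphi^0_a(y)=\sum_i\lambda_i\nabla\varphi^0_{a_i}(y),\qquad\sum_i\lambda_i=1,$$
then the Hessian of $\varphi^0_a-\sum\lambda_i\varphi^0_{a_i}$ at $y$ has rank at least $2$ on the space
$$\mathcal T=\{e\in\R^{2d}:\nabla\varphi^0_{a_1}(y)\cdot e=\dots=\nabla\varphi^0_{a_j}(y)\cdot e\}.$$
\end{lemma}
\begin{proof}
We first consider one factor $\partial X$ and fix $\xi$. By (\ref{twist}) we can parametrize the points $\zeta\neq\xi$ by $p=\nabla_\xi\Phi(\xi,\zeta)\in\R^d$. Then $M(p)=\Hess_\xi\Phi(\xi,\zeta)$ is a rational function of $p$ without real poles. We claim that almost every $(p_1,\dots,p_j)$ has the following property.
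\begin{quote}
$(*)$ If $p=\sum\lambda_ip_i$ with $\sum\lambda_i=1$ and $p\notin\{p_1,\dots,p_j\}$, then there is $e\in\R^d$ with $p_1\cdot e=\dots=p_j\cdot e$ and $\big(M(p)-\sum\lambda_iM(p_i)\big)e\neq0$.
\end{quote}
Property $(*)$ concerns a Hessian at a critical point, so it does not depend on the coordinates. It is also unchanged if a function of $\xi$ alone is added to $\Phi$. We may therefore compute with (\ref{gauge}) at $\xi=0$.

For an affine hyperplane $\Pi=\{p:p\cdot e=c\}$, let $\nu(\Pi)$ be the dimension of the span of the components of $M(p)e$, modulo affine functions on $\Pi$. Take for $e$ a unit vector of $\mathfrak z$, and take $c=0$. At the points $\zeta=(Z,0)$ we find
$$p=\big(-2|Z|^{-2}Z,\ 0\big)\in\Pi,\qquad M(p)e=\big(-2|Z|^{-4}J_eZ,\ |Z|^{-4}e\big).$$
Comparing degrees of homogeneity gives $\nu(\Pi)\geq\dim\mathfrak v+1\geq3$. By analyticity, $\nu(\Pi)\geq3$ for a dense open set of hyperplanes.

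For such a hyperplane, let $\mathcal V$ be the complex Zariski closure of $\{[1:p:M(p)e]:p\in\Pi\}$. It is irreducible and has codimension $\nu(\Pi)\geq3$ in its linear span. The generalized trisecant lemma \cite[Proposition 2.6]{CC} states that on an irreducible non-degenerate complex projective variety of codimension at least $j$, the span of $j$ general points contains no further point of the variety. Hence $(*)$ holds for almost all tuples in $\Pi^j$.

Since $j\leq d$, every non-empty open set of tuples meets $\Pi^j$ for an open set of hyperplanes $\Pi$. The set where $(*)$ fails is thus semialgebraic with empty interior, and the claim follows.

Let $Z_j$ be the closure of the set where affine independence or $(*)$ fails in one of the two factors. Take a point outside $Z_j$ and an $a$ as in the statement. If $a$ agreed with some $a_i$ in one factor, then $\lambda_i=1$ and the other coefficients would vanish, so $a=a_i$. Hence $(*)$ applies in both factors.

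The Hessian is a direct sum $M_1\oplus M_2$. The space $\mathcal T$ contains $\mathcal T_1\oplus\mathcal T_2$, where $\mathcal T_i$ is the corresponding space for one factor. By affine independence, $\mathcal T$ projects onto each factor $\R^d$. If $M_1|_{\mathcal T_1}$ and $M_2|_{\mathcal T_2}$ are both non-zero, the rank is at least $2$. Otherwise, say $M_1|_{\mathcal T_1}=0$. By $(*)$ there is $e\in\mathcal T_1$ with $M_1e\neq0$. Then $(e,0)$ is isotropic but not in the radical of the form on $\mathcal T$. So again the rank is at least $2$.
\end{proof}

We use three standard facts from semialgebraic geometry \cite{BCR}. A positive semialgebraic function of $\beta$ is at least a power of $\beta$ as $\beta\to0$. A continuous semialgebraic function $\mathcal E\geq0$ on a compact semialgebraic set satisfies $\operatorname{dist}(\cdot,\mathcal E^{-1}(0))\ll\mathcal E^c$ for some $c>0$, unless it has no zeros. Finally, the $\sigma$-neighbourhood of a bounded semialgebraic set of measure zero has volume $O(\sigma)$.

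\begin{lemma}\label{degenerate}
Let $\Omega_2$ be the set of $h$ for which $I(h)$ contains a tuple with $J<2\alpha_1$. If $A_0$ is large enough, then $\vol(\Omega_2)\ll H^{-4}$.
\end{lemma}
\begin{proof}
For $h\in\Omega_2$ take a shortest such tuple $(v_1,\dots,v_{j+1})$. Then $1\leq j\leq3$, and $(v_1,\dots,v_j)$ has $J\geq\alpha_1$. Write $a_i=a_{v_i}$.

By (\ref{close}), the points $h$ for which two of the $a_i$ are within $\beta$ of each other have measure $O(K^4\beta^3)$. By Lemma \ref{expect}, those for which $(y,a_1,\dots,a_j)$ is within $\beta$ of $Z_j$ have measure $O(K^6\beta^{1/2})$. Both bounds are $O(H^{-4})$. For a given tuple, let $\mathcal S$ be the set of remaining points $h$.

\emph{The size of $\mathcal S$.} Take $(y_0,s_0)\in\mathcal S$. There is a unit vector $(\mu_i)$ with $\sum\mu_i=0$ such that $\Lambda=\sum\mu_i\varphi_{v_i}$ satisfies $\nabla\Lambda(y_0)\ll\alpha_1^{1/4}$.

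For the model phases, consider $|\nabla\Lambda|$ plus the second largest singular value of $\Hess\Lambda|_{\mathcal T}$. By Lemma \ref{rank}, this sum has a positive minimum over all such $(\mu_i)$ and all configurations which are $\beta$-separated and at distance at least $\beta$ from $Z_j$. The minimum is semialgebraic in $\beta$, and so it is at least a fixed power of $\beta$. The same applies to the smallest singular value of the differential of
$$\Xi=(\varphi_{v_2}-\varphi_{v_1},\dots,\varphi_{v_j}-\varphi_{v_1}).$$
The derivatives of the true and the model phases differ by $O(\sigma_0)$. So there is a constant $L$ such that, for $A_0$ large, $\Hess\Lambda(y_0)|_{\mathcal T}$ has two eigenvalues of modulus at least $\beta^L$, and all singular values of $d\Xi(y_0)$ are at least $\beta^L$.

We work in the ball of radius $\beta^{4L}$ about $y_0$, where $\nabla\Lambda\ll\beta^{4L}$. There the level sets of $\Xi$ are graphs over $\mathcal T$ with slopes $O(\beta^{3L})$ and second derivatives $O(\beta^{-L})$. On each of them, the Hessian of $\Lambda$ equals $\Hess\Lambda(y_0)|_{\mathcal T}+O(\beta^{3L})$.

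Slice these level sets parallel to the plane spanned by the two eigenvectors. On each slice, the gradient of the restriction of $\Lambda$ is bi-Lipschitz with constant $O(\beta^{-L})$. The part of $\{\Lambda\ll\tau\}$ where this gradient has a given dyadic size above $\tau^{1/2}$ therefore has area $O(\beta^{-O(1)}\tau)$. So does the part where the gradient is below $\tau^{1/2}$.

On $\mathcal S$ the quantities $\Xi$, $\Lambda$ and $u_{v_1}$ are all $O(\tau)$. Covering the projection of $\mathcal S$ to $\cY$ by $\beta^{-O(1)}$ such balls, we obtain
\begin{equation}\label{sublevel}
\vol(\mathcal S)\ll\beta^{-O(1)}\tau^{j+1}\log T.
\end{equation}

\emph{The number of tuples with $\mathcal S\neq\emptyset$.} Consider the function
$$\mathcal E=\min_{y\in\cY}\Big(J_0(y,a_1,\dots,a_{j+1})+\sum_i\big|e^{2r_i+2\varphi^0_{a_i}(y)}-e^{2r_1+2\varphi^0_{a_1}(y)}\big|\Big).$$
It is continuous and semialgebraic in the variables $a_i$ and $e^{2r_i}$. If $\mathcal E=0$, then $(r_1-r_i)_{i\geq2}$ is a critical value of $y\mapsto(\varphi^0_{a_i}-\varphi^0_{a_1})_{i\geq2}$. By Sard's theorem the zero set of $\mathcal E$ has measure zero.

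A tuple with $\mathcal S\neq\emptyset$ has $\mathcal E\ll\alpha_1$. So its parameters lie within $O(\alpha_1^c)$ of the zero set, for a fixed $0<c\leq1$. By Lemma \ref{spacing}(i) there are $O(N^{j+1}\alpha_1^c)$ such tuples.

Together with (\ref{sublevel}), this gives total measure $O(K^8\beta^{-O(1)}\alpha_1^c\log T)$. The exponents here do not depend on $A_0$ or $\delta$. Hence the measure is $O(H^{-4})$ for $A_0$ large.
\end{proof}

\subsection{Proof of Proposition \ref{mainprop}}
Put $\Omega=\Omega_1\cup\Omega_2$. Let $\mathcal N(h)$ be the number of tuples in $I(h)$ with $J\geq\alpha_1$. Outside $\Omega_1$ we have $\mathcal N\ll H^4$. So Lemmas \ref{expect}, \ref{heavy} and \ref{degenerate} give
\begin{equation}\label{bad}
\int_\Omega\mathcal N(h)\,dh\ll1.
\end{equation}
Up to a negligible error, $|f(h)|^2\ll(\#I(h))^2$. A pair with $J<\alpha_1$ has $a_v-a_{v'}\ll\alpha_1$ by (\ref{gradient}). Hence (\ref{bad}) and (\ref{close}) yield
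\begin{equation}\label{second}
\int_\Omega|f|^2\,dh\ll1+K^4\alpha_1^3\ll1.
\end{equation}

Now expand
$$|f|^4=\sum f_{v_1}f_{v_2}\overline{f_{v_3}f_{v_4}}=\Sigma_0+\Sigma_1,$$
where $\Sigma_0$ consists of the terms in which every index occurs at least twice. By (\ref{diagonal}), $\int|\Sigma_0|\ll K^2$.

Let $\omega:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\Sigma_1'$ by multiplying each term of $\Sigma_1$ by $\omega(J/\alpha_1)$, where $J$ belongs to the tuple of distinct indices of that term. Up to negligible errors, $\Sigma_1'=\Sigma_1$ outside $\Omega_2$, and $\Sigma_1'\ll\mathcal N$ everywhere.

In each term of $\Sigma_1'$, some index $v$ occurs exactly once. On the set $\{J\geq\alpha_1\}$ there is a vector field $\mathcal X$ with $\mathcal Xu_v=1$ and $\mathcal Xu_{v'}=0$ for the other indices $v'$. We obtain it by inverting the Gram matrix of the gradients, so its derivatives of order $i$ are $O(\alpha_1^{-2-2i})$.

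We integrate by parts along $\mathcal X$, using the Schwartz antiderivatives of $\psi$. The other factors $\psi(Tu_{v'})$ are annihilated by $\mathcal X$, so each step gains $T^{-1}\alpha_1^{-4}\leq T^{-1/2}$. Thus $\int\Sigma_1'$ is negligible. With (\ref{bad}) we conclude that
\begin{equation}\label{fourth}
\int_{\Omega^c}|f|^4\,dh\ll K^2+\Big|\int\Sigma_1'\,dh\Big|+\int_\Omega|\Sigma_1'|\,dh\ll K^2.
\end{equation}

Finally let $f_2$ be the restriction of $f$ to $\{|f|>K^{3/4}\}$, and let $f_1=f-f_2$. By (\ref{second}) and (\ref{fourth}),
$$\|f_2\|_2^2\ll1+K^{-3/2}K^2\ll K^{1/2}.$$
This proves Proposition \ref{mainprop}, and with it Theorems \ref{spectral} and \ref{main}. \qed

\section{Limits of the method and a conjecture}
Our proof does not cover real hyperbolic manifolds, because the computation in Lemma \ref{rank} uses a non-zero vector of $\mathfrak z$. For hyperbolic surfaces there is a more basic obstruction: $\cH$ has dimension $3$, so four wave fronts are never transversal. We have also not treated non-compact quotients.

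The factors $\Delta(g)$ in (\ref{trace}) depend on the holonomy of $g$, and removing them trivially costs $O(x^{2\rho-1})$. This is therefore the natural target for an argument that uses only the spectrum of the Laplacian on functions. For the manifolds considered here we propose the following, which is far beyond what we prove:
$$\textbf{Conjecture:}\qquad E(x)\ll_\varepsilon x^{2\rho-1+\varepsilon}\quad\text{for every }\varepsilon>0.$$

\begin{thebibliography}{99}
\bibitem{AR} A. Acosta Reche, \emph{On the prime geodesic theorem}, arXiv:2610.01998.
\bibitem{BCCFL} O. Balkanova, D. Chatzakos, G. Cherubini, D. Frolenkov and N. Laaksonen, \emph{Prime geodesic theorem in the 3-dimensional hyperbolic space}, Trans. Amer. Math. Soc. \textbf{372} (2019).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017).
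\bibitem{CC} L. Chiantini and C. Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. \textbf{354} (2002).
\bibitem{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi and F. Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. \textbf{87} (1991).
\bibitem{DG} D. DeGeorge, \emph{Length spectrum for compact locally symmetric spaces of strictly negative curvature}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977).
\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998).
\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993).
\bibitem{Ga} R. Gangolli, \emph{The length spectra of some compact manifolds of negative curvature}, J. Differential Geom. \textbf{12} (1977).
\bibitem{GW} R. Gangolli and G. Warner, \emph{Zeta functions of Selberg's type for some noncompact quotients of symmetric spaces of rank one}, Nagoya Math. J. \textbf{78} (1980).
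\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019).
\bibitem{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968).
\bibitem{Iw} H. Iwaniec, \emph{Prime geodesic theorem}, J. Reine Angew. Math. \textbf{349} (1984).
\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996).
\bibitem{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H^2$}, Publ. Math. IH\'ES \textbf{81} (1995).
\bibitem{Mo} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies \textbf{78}, Princeton, 1973.
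\bibitem{Ra} B. Randol, \emph{On the asymptotic distribution of closed geodesics on compact Riemann surfaces}, Trans. Amer. Math. Soc. \textbf{233} (1977).
\bibitem{Sa} P. Sarnak, \emph{The arithmetic and geometry of some hyperbolic three manifolds}, Acta Math. \textbf{151} (1983).
\bibitem{SY} K. Soundararajan and M. Young, \emph{The prime geodesic theorem}, J. Reine Angew. Math. \textbf{676} (2013).
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. \textbf{138}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
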